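# Construction of the complex Grosse–Wulkenhaar model in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the ultraviolet cutoff from the self-dual complex $\phi^4$ model on four-dimensional Moyal space, at finite noncommutativity and without a planar limit. For every coupling $0<\lambda\le1/\pi$ we obtain a one-parameter family of non-Gaussian probability measures on tempered distributions. The cutoff measures converge without passing to subsequences. The threshold is sharp: for $\lambda>1/\pi$, every choice of bare masses gives white noise. The measures reduce to the massive free field at weak coupling, and they have the exact anomalous exponent $\arcsin(\pi\lambda)/\pi$.

## 1. Results

For $a=(a_1,a_2)\in\{0,1,\dots\}^2$ put $E_a=a_1+a_2$. The value $l$ has multiplicity $l+1$. In the matrix basis, the complex Grosse–Wulkenhaar model on Moyal $\mathbb R^4$ at the self-dual point is the probability measure proportional to

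$$
\exp\Big(-\sum_{a,b}(E_a+E_b+m)|\Phi_{ab}|^2-\frac\lambda2\operatorname{Tr}(\Phi\Phi^*)^2\Big)\,d\Phi \tag{1}
$$

on complex matrices indexed by $\{a:E_a\le\Lambda\}$. This is the action (II.3) of Disertori, Gurau, Magnen and Rivasseau [DGMR]. Here $\lambda>0$, and $m\in\mathbb R$ is the bare mass parameter. The finite noncommutativity $\theta$ has been absorbed into $m$ and the scale of $\Phi$.

### Previous results

In two dimensions the model is super-renormalizable. Wang [W] proved Borel summability of the free energy of the real model. Song, Weber and Wulkenhaar [SWW] constructed its measure for all $\lambda\ge0$. They state the four-dimensional construction as a conjecture.

In four dimensions the model is just renormalizable. Grosse and Wulkenhaar [GW1] proved perturbative renormalizability. The beta function vanishes to all orders by [DGMR], which proposes the non-perturbative construction as the next goal. The planar limit was solved by Grosse, Hock and Wulkenhaar [GW2, GHW], who found the exponent

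$$\alpha=\arcsin(\pi\lambda)/\pi .$$

Non-planar corrections have been treated genus by genus: see [BH] for the complex model and [HLW] for the real one. To my knowledge, neither model has been constructed in four dimensions at finite $\theta$ for any $\lambda>0$.

### New results

Define the renormalized field and its fourth moment by

$$\phi=\Phi\big/\big(\mathbb E|\Phi_{00}|^2\big)^{1/2},\qquad \beta_\Lambda(m)=\mathbb E|\phi_{00}|^4 .$$

Extend $\phi$ by zero beyond the cutoff. Through the matrix basis, its law $\nu_{\Lambda,m}$ is a measure on $\mathcal S'(\mathbb R^4)$. We renormalize the mass by fixing $\beta_\Lambda$. The coupling is held fixed.

**Theorem 1 (construction and classification).** For every $\lambda>0$ there are a number $\beta_*(\lambda)\le2$ and probability measures $\nu_\beta$ on $\mathcal S'(\mathbb R^4)$, $\beta\in[\beta_*,2]$, with the following properties.

1. $\beta_*<2$ if and only if $\lambda\le1/\pi$.
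2. For each $\beta\in[\beta_*,2)$ and each $\Lambda$, exactly one $m$ satisfies $\beta_\Lambda(m)=\beta$.
3. Let $\Lambda_j\to\infty$ and let $m_j$ be arbitrary. All limit points of $\beta_{\Lambda_j}(m_j)$ lie in $[\beta_*,2]$. If $\beta_{\Lambda_j}(m_j)\to\beta$, then $\nu_{\Lambda_j,m_j}\to\nu_\beta$ weakly and with all moments.
4. Under $\nu_2$ the entries are independent standard complex Gaussians. For $\beta<2$, the measure $\nu_\beta$ is not Gaussian.
5. All these measures satisfy $\mathbb E|\phi_{ab}|^{2k}\le k!\,[C_\lambda(1+E_a)(1+E_b)]^k$.

First-order perturbation theory around the propagator $(E_a+E_b+\mu)^{-1}$ gives $\beta=2-2\lambda/\mu^2$. The next theorem shows that fixing $\beta$ in this way does fix the renormalized mass at $\mu$.

**Theorem 2 (weak coupling).** Fix $\mu>0$. Let $\lambda\to0$ and $\beta=2-2\lambda/\mu^2+o(\lambda)$. Then $\beta\in(\beta_*,2)$ for small $\lambda$. All moments of $\nu_\beta$ converge to those of the free field with $\mathbb E|\phi_{ab}|^2=\mu/(E_a+E_b+\mu)$.

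**Theorem 3 (anomalous dimension).** For $0<\lambda\le1/\pi$ and $\beta_*<\beta<2$,

$$\mathbb E_{\nu_\beta}|\phi_{aa}|^2=E_a^{-1-\alpha+o(1)}\qquad(E_a\to\infty).$$

The free exponent is $-1$, so the interaction persists at arbitrarily high energies.

I do not treat the real field or the model away from self-duality. I make no claim about Borel summability or reflection positivity.

### Method and credits

We express all moments through a single closed subspace of the Bargmann–Fock space. We then prove that the possible limits of this subspace are totally ordered by inclusion, so one renormalization condition determines the limit.

Several ingredients come from earlier work.

- The duality for Ginibre characteristic polynomials is known (see [F]). So is the appearance of quartic integrals at the Ginibre edge [DS, AAKP].
- Integrating out a triangular matrix to obtain commuting transfer matrices follows [CM, EP]. Our transfer operator has the Capelli form of [MTV].
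- The ordering argument adapts de Branges' method, which was applied to Fock-type spaces in [ABBH].
- The link between such kernels and obstacle problems is familiar from [HM].

## 2. Fock space

Let $\mathcal F$ be the space of entire functions in $L^2(\gamma)$, where $d\gamma=e^{-|z|^2/\lambda}d^2z/(\pi\lambda)$. Inner products are linear in the first variable. Let $e_z$ be the unit vector with $\langle F,e_z\rangle=F(z)e^{-|z|^2/2\lambda}$. Translations act unitarily on $\mathcal F$ through the Weyl operators.

For a closed subspace $H$ with orthogonal projection $Q_H$, put

$$\chi_H(z)=\|Q_He_z\|^2\in[0,1].$$

Then $K_H=\chi_He^{|z|^2/\lambda}$ is the diagonal of the reproducing kernel of $H$.

Put $X=\lambda\,d/dz$, so that $X^*$ is multiplication by $z$. The Bargmann transform identifies $\mathcal F$ with $L^2(\mathbb R,dv)$, where $v=X+X^*$ and $X=v/2+\lambda\partial_v$. In this picture $|e_z(v)|^2$ is the normal density with mean $2\operatorname{Re}z$ and variance $\lambda$.

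Define

$$p_L(z)=\prod_{E_a\le L}(E_a-z),\qquad Z_L=\{F\in\mathcal F:F/p_L\text{ is entire}\},\qquad H_*=\bigcap_LZ_L .$$

The space $V_L=Z_L^\perp$ is spanned by $z^je^{lz/\lambda}$, $0\le j\le l\le L$. The subspace attached to (1) is

$$H_{\Lambda,m}=Z_\Lambda\cap\operatorname{Ran}\Pi_m,\qquad \Pi_m=\mathbf 1_{v<-m}.$$

Its projection is $\Pi_m$ minus the projection onto $\Pi_mV_\Lambda$. Exponential polynomials in $z$ are real analytic in $v$, so $\Pi_m$ is injective on them. Hence $H_{\Lambda,m}$ decreases strictly in $m$, and its projection is strongly continuous. The limits at $m=-\infty$ and $m=+\infty$ are $Z_\Lambda$ and $0$.

Call $\psi$ *admissible* if $|p_L|^2\psi$ is locally bounded and $\psi=O(|z|^{-2})$ at infinity. For $H\subset Z_L$, let $T_H[\psi]$ be the operator of the form $\int\psi F\bar G\,d\gamma$ on $H$, extended by zero. Its trace norm and Hilbert–Schmidt norm satisfy

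$$
\|T_H[\psi]\|_1\le\int|\psi|\chi_H\frac{d^2z}{\pi\lambda},\qquad
\|T_H[\psi]\|_2^2\le\int|\psi|^2\chi_H\frac{d^2z}{\pi\lambda}. \tag{2}
$$

When the first integral is finite, the trace is $\int\psi\chi_H\,d^2z/(\pi\lambda)$.

We have $\chi_H\le\chi_{Z_L}\le C|p_L|^2$. Applying the first bound on a large disc and the second outside it shows that $T_H[\psi]$ is Hilbert–Schmidt. Since $T_H[\psi]=Q_HT_{Z_L}[\psi]Q_H$, strong convergence of $Q_H$ implies Hilbert–Schmidt convergence of $T_H[\psi]$. We write

$$T_H=T_H[\lambda|z|^{-2}].$$

## 3. An exact formula for all moments

Let $\mathcal P_{L,k}$ be the space of homogeneous polynomials of degree $k$ in variables $w_{ab}$ with $E_a,E_b\le L$. Give it the inner product $\langle p,q\rangle=\mathbb E\,p(w)\overline{q(w)}$, where the $w_{ab}$ are independent standard complex Gaussians. With $\partial_{ab}=\partial/\partial w_{ab}$, define

$$
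\mathcal M(z)=\sum_{|S|=|S'|}\lambda^{|S|}\,
\frac{\det(w_{ab})_{S\times S'}\;\det(\partial_{ab})_{S\times S'}}{\prod_{a\in S}(E_a-z)\prod_{b\in S'}(E_b-\bar z)} .
$$

The sum runs over finite sets of indices, and the empty term is $1$. On $\mathcal P_{L,k}$ only indices with $E_a,E_b\le L$ contribute. So $\mathcal M(z)$ preserves this space, the matrix entries of $\mathcal M-1$ are admissible, and

$$
\mathcal M(z)=1+\frac{k\lambda}{|z|^2}+O(|z|^{-3}),\qquad
\mathcal M(z)w_{ab}^k=\Big(1+\frac{k\lambda}{(E_a-z)(E_b-\bar z)}\Big)w_{ab}^k. \tag{3}
$$

The first identity uses $\sum w_{ab}\partial_{ab}=k$. Its non-integrable term is a scalar proportional to $k$. This is why a single field renormalization will suffice.

Fix $\Lambda\ge L$ and let $N$ be the matrix size. For $t>0$ put $D=\operatorname{diag}(t+E_a)$. Let $\mathbb E_n$ denote expectation for $N\times N$ matrices with density proportional to

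$$\det(1+\lambda D^{-1}wD^{-1}w^*)^n\,e^{-\operatorname{Tr}ww^*}. \tag{4}$$

**Lemma 4.** The operators $\mathcal M(z)$ commute with each other. For $p,q\in\mathcal P_{L,k}$,

$$\mathbb E_n[p(w)\overline{q(w)}]=\mathbb E\Big\langle\prod_{i=1}^n\mathcal M(z_i)\,p,\;q\Big\rangle, \tag{5}$$

where $(z_i)$ is the determinantal point process of the subspace

$$H_n=e^{-tz/\lambda}p_\Lambda(z)\cdot\{\text{polynomials of degree}<n\}.$$

*Proof.* For $N\times N$ matrices $J,J'$ put

$$d_\zeta(J,J')=\det\begin{pmatrix}D-\zeta&J\\-J'^{\mathsf T}&D-\bar\zeta\end{pmatrix}.$$

Let $Y$ and $\Gamma$ be matrices of sizes $N$ and $n$ with independent centred complex Gaussian entries of variance $\lambda$. We first show that

$$
\mathbb E\,d_0(J+Y,J'+\bar Y)^n=
\mathbb E\det\begin{pmatrix}D\otimes1-1\otimes\Gamma&J\otimes1\\-J'^{\mathsf T}\otimes1&D\otimes1-1\otimes\Gamma^*\end{pmatrix}. \tag{6}
$$

Write both sides as Grassmann integrals in variables $\vartheta_{ai},\omega_{bi}$ and their conjugates, $1\le i\le n$. The sources $J_{ab}$ and $J'_{ab}$ couple to the even elements $\xi^i_{ab}=\bar\vartheta_{ai}\omega_{bi}$ and $\eta^i_{ab}=-\bar\omega_{bi}\vartheta_{ai}$. Averaging over $Y$ produces the factor $\exp(\lambda\sum_{i,j}\xi^i\cdot\eta^j)$. Averaging over $\Gamma_{ij}$ produces

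$$\exp\Big(\lambda\sum_{a,b}\bar\vartheta_{ai}\vartheta_{aj}\bar\omega_{bj}\omega_{bi}\Big)=\exp(\lambda\,\xi^i\cdot\eta^j).$$

This proves (6).

List the eigenvalues $\zeta_i$ of $\Gamma$ in uniformly random order. By the Schur decomposition, $\Gamma$ is unitarily conjugate to a triangular matrix with diagonal $(\zeta_i)$. Its entries above the diagonal are independent Gaussians of variance $\lambda$, independent of $(\zeta_i)$. The conditional expectation $g_\zeta(J,J')$ of the determinant on the right of (6) is therefore the Grassmann integral for $\prod_id_{\zeta_i}$ with the extra factor $\exp(\lambda\sum_{i<j}\xi^i\cdot\eta^j)$.

For a polynomial $f(J,J')$, let $:\!f\!:$ be the operator $f(\sqrt\lambda\,\partial,\sqrt\lambda\,w)$ with all derivatives on the right. Moving $e^{\sqrt\lambda\xi^i\cdot\partial}$ to the right of $e^{\sqrt\lambda\eta^j\cdot w}$ produces $e^{\lambda\xi^i\cdot\eta^j}$. Hence

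$$:\!g_\zeta\!:\;=\;:\!d_{\zeta_1}\!:\cdots:\!d_{\zeta_n}\!:\;.$$

A Schur complement and the Cauchy–Binet formula give $:\!d_\zeta\!:\;=|p_\Lambda(z)|^2\mathcal M(z)$ with $z=\zeta-t$. Since $g_\zeta$ is symmetric in the $\zeta_i$, the case $n=2$ proves commutativity.

Applying $:\!\cdot\!:$ to the left side of (6) gives $d_0(\sqrt\lambda\,\partial,\sqrt\lambda\,w)^n$ with all derivatives on the *left*. Its matrix element between $p$ and $q$ is the Gaussian expectation of $d_0(\sqrt\lambda\,\bar w,\sqrt\lambda\,w)^np\bar q$. Up to a constant, this is integration against (4).

Now divide by the case $p=q=1$. By Ginibre's eigenvalue formula, the points $z_i$ acquire a density proportional to

$$\prod_{i<j}|z_i-z_j|^2\prod_i|p_\Lambda(z_i)|^2e^{-|z_i+t|^2/\lambda}.$$

This is the determinantal process of $H_n$. ∎

On $\mathcal P_{L,k}$ write $\mathcal M(z)-1=\sum_s\psi_s(z)B_s$, where $(B_s)$ is a Hilbert–Schmidt orthonormal basis of the span of the matrices $\mathcal M(z)-1$. The $B_s$ commute and the $\psi_s$ are admissible. For $H\subset Z_L$ define

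$$\delta_H(y)={\det}_2\Big(1+\sum_sy_sT_H[\psi_s]\Big),$$

$$\mathcal D(H)=\delta_H(B)\,\exp\int\Big(\mathcal M(z)-1-\frac{k\lambda}{|z|^2}\Big)\chi_H(z)\frac{d^2z}{\pi\lambda}. \tag{7}$$

Here $\det_2$ is the extension of $\det(1+T)e^{-\operatorname{Tr}T}$ to Hilbert–Schmidt operators. It is Lipschitz on bounded sets [Si, Ch. 9]. The function $\delta_H$ is entire, and $\delta_H(B)$ is defined by its Taylor series.

Under strong convergence of $Q_H$, the function $\delta_H$ converges locally uniformly. The integral in (7) converges by (3) and dominated convergence. Thus **$\mathcal D(H)$ is continuous under strong convergence of $Q_H$.**

**Proposition 5.** For $H=H_{\Lambda,m}$ and $p,q\in\mathcal P_{L,k}$ with $L\le\Lambda$,

$$\mathbb E\big[p(\phi)\overline{q(\phi)}\big]=\frac{\langle\mathcal D(H)p,q\rangle}{\det_2(1+T_H)^k}. \tag{8}$$

Moments with $\deg p\ne\deg q$ vanish by phase invariance.

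*Proof.* Andréief's identity gives

$$\mathbb E\prod_i\Big(1+\sum_sy_s\psi_s(z_i)\Big)=\det\Big(1+\sum_sy_sT_{H_n}[\psi_s]\Big).$$

This is a polynomial identity in $y$, so we may substitute the commuting matrices $B_s$. Then (5) becomes

$$\mathbb E_n[p\bar q]=e^{k\operatorname{Tr}T_{H_n}}\langle\mathcal D(H_n)p,q\rangle .$$

By (3), $\mathbb E_n|w_{00}|^2=e^{\operatorname{Tr}T_{H_n}}\det_2(1+T_{H_n})$. So (8) holds for the normalized matrix $w$, with $H=H_n$.

Let $n\to\infty$, with $t>0$ determined by $t-n\lambda/t=m$. Substitute $w=t^{-1/2}D^{1/2}\Phi D^{1/2}$. The negative logarithm of (4) becomes

$$\sum_{a,b}\Big(m+E_a+E_b+\frac{E_aE_b}t\Big)|\Phi_{ab}|^2+n\operatorname{Tr}\Big[\frac\lambda t\Phi\Phi^*-\log\Big(1+\frac\lambda t\Phi\Phi^*\Big)\Big].$$

This converges to the action in (1), because $n\lambda^2/t^2\to\lambda$. We have $s-\log(1+s)\ge s^2/(2+2s)$. So for any $C$, the second term exceeds $C\operatorname{Tr}\Phi\Phi^*-C'$ for all large $n$. All moments therefore converge.

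It remains to identify the limit of $H_n$. The space $e^{-tz/\lambda}\{\deg<n+N\}$ is the spectral subspace where $(X^*+t)(X+t)<\lambda(n+N)$, that is, where

$$v+(X^*X-\lambda N)/t<-m .$$

The operators on the left converge to $v$ on polynomials, which form a common core. This gives strong resolvent convergence. Since $v$ has no eigenvalues, the spectral projections $\Pi^{(n)}$ converge strongly to $\Pi_m$.

Finally, $Q_{H_n}$ is $\Pi^{(n)}$ minus the projection onto $\Pi^{(n)}V_\Lambda$. As $\Pi_m$ is injective on the finite-dimensional space $V_\Lambda$, we obtain $Q_{H_n}\to Q_H$ strongly. ∎

### Consequences

Let $\tau_i$ be the eigenvalues of $T_H$. By (3) and (8), $\beta_\Lambda(m)=\beta(H_{\Lambda,m})$, where

$$\beta(H)=2\prod_i\frac{1+2\tau_i}{(1+\tau_i)^2}=2\prod_i\Big(1-\frac{\tau_i^2}{(1+\tau_i)^2}\Big). \tag{9}$$

Suppose $H\subsetneq H'\subset Z_0$. By the min–max principle, each eigenvalue of $T_H$ is at most the corresponding eigenvalue of $T_{H'}$. Also $\|T_H\|_2<\|T_{H'}\|_2$, since $T_{H'}$ is positive definite on $H'\ominus H$. Hence

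$$H\subsetneq H'\quad\Longrightarrow\quad\beta(H)>\beta(H'). \tag{10}$$

Next put $G_a=\mathbb E|\phi_{aa}|^2$. On the space of functions vanishing at $E_a$, the operator with symbol $\lambda|z-E_a|^{-2}$ has eigenvalues $1,\frac12,\frac13,\dots$, as one sees by translating to the origin. Any compression $T$ of it therefore satisfies $e^{-\pi^2/12}\le\det_2(1+T)\le1$. So (8) gives

$$\Big|\log G_a-\frac1\pi\int\big(|z-E_a|^{-2}-|z|^{-2}\big)\chi_H\,d^2z\Big|\le\frac{\pi^2}{12}. \tag{11}$$

We also have $\chi_H(z)\le1-e^{-|z-E_a|^2/\lambda}\le|z-E_a|^2/\lambda$. It follows that $G_a\le C_\lambda(1+E_a)^2$.

Finally, (5) gives

$$\mathbb E_n|w_{aa}|^{2k}=k!\det\big(1+kT_{H_n}[\lambda|z-E_a|^{-2}]\big)\le k!\,(\mathbb E_n|w_{aa}|^2)^k.$$

The modulus of the eigenvalue in (3) for $(a,b)$ is at most the geometric mean of those for $(a,a)$ and $(b,b)$. Apply Cauchy–Schwarz in (5) and let $n\to\infty$. This gives

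$$\mathbb E|\phi_{ab}|^{2k}\le k!\,(G_aG_b)^{k/2}\le k!\,[C_\lambda(1+E_a)(1+E_b)]^k, \tag{12}$$

uniformly in $\Lambda$ and $m$.

## 4. The threshold

**Lemma 6.** $H_*\ne0$ if and only if $\lambda\le1/\pi$.

*Proof.* Let $0\ne F\in H_*$. The function $f(\zeta)=F(\sqrt\zeta)$ on the right half-plane satisfies $\log|f|\le|\zeta|/(2\lambda)+C$. It vanishes to order at least $l+1$ at $l^2$. Carleman's formula [Ti, §3.7] gives

$$\sum_{1\le l^2<R}(l+1)\Big(\frac1{l^2}-\frac{l^2}{R^2}\Big)\le\frac1{2\pi}\int_1^R\Big(\frac1{y^2}-\frac1{R^2}\Big)\log|f(iy)f(-iy)|\,dy+O(1).$$

The left side is $\frac12\log R+O(1)$. The right side is at most $\frac1{2\pi\lambda}\log R+O(1)$. So $\lambda\le1/\pi$.

Conversely, let $F_0(z)=\prod_{l\ge1}(1-z^4/l^4)^l$. For $|z|=r\ge2$ we have $\log|F_0|\le\sum_lg(l)$, where $g(s)=s\log(1+r^4/s^4)$. Now $\int_0^\infty g=\pi r^2/2$ and $|g''(s)|\le C\min(s^{-1},r^4s^{-5})$. The trapezoid rule gives

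$$\log|F_0(z)|\le\pi r^2/2+O(\log r).$$

Divide $F_0$ by a polynomial of high degree formed from its negative zeros. The quotient lies in $\mathcal F$ whenever $\lambda\le1/\pi$. Its Weyl translate by one unit has a zero of order $l+1$ at each $l\ge0$. ∎

## 5. The limit spaces form a chain

### 5.1 A half-plane estimate

Write $H=H_{\Lambda,m}$ and $V=H^\perp=V_\Lambda+\operatorname{Ran}\mathbf 1_{v>-m}$.

**Lemma 7.** There is $c=c(\Lambda,m)\le0$ such that $\int v|f(v)|^2dv\ge2c\|f\|^2$ for all $f\in V$, and

$$1-\chi_H(z)\le4e^{-(c-\operatorname{Re}z)^2/2\lambda}\quad\text{for }\operatorname{Re}z<c, \tag{13}$$

$$\chi_H(z)\le e^{-(z-c)^2/\lambda}\quad\text{for real }z\in(c,0). \tag{14}$$

*Proof.* First replace the energies by distinct numbers $0\le\varepsilon_1<\dots<\varepsilon_N$, and replace $V_\Lambda$ by the span of the $e_{\varepsilon_i}$. Take independent Brownian bridges from $2\varepsilon_i$ to $2\varepsilon_i$ in time $4\lambda$, with midpoints $v_i$. Let $\Omega$ be the event that the bridges do not meet and $v_N<-m$.

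By the Karlin–McGregor formula [KM], the unnormalized density of the midpoints on $\Omega$ is $\det[e_{\varepsilon_i}(v_j)]^2$. Thus $\mathbb P(\Omega)$ is the Gram determinant of the vectors $\Pi_me_{\varepsilon_i}$. Given $\Omega$, the midpoints form the determinantal process of the projection $P_0$ onto the span of these vectors.

Put $2c=\mathbb E[v_1\mid\Omega]$. Since $\Omega$ is convex, Prékopa's theorem shows that the conditional density of $v_1$ is a Gaussian of variance $\lambda$ times a log-concave function. By the Brascamp–Lieb inequality [BL], every exponential tilt of this density has variance at most $\lambda$. Therefore

$$\mathbb E[e^{s(v_1-2c)}\mid\Omega]\le e^{\lambda s^2/2}\qquad(s\in\mathbb R). \tag{15}$$

For a unit vector $f\in V$ and $y\le-m$,

$$\int_{-\infty}^y|f|^2\le\|P_0\mathbf 1_{v<y}P_0\|\le1-\det(1-P_0\mathbf 1_{v<y}P_0)=\mathbb P(v_1<y\mid\Omega).$$

For $y>-m$ the last probability is $1$. So $|f|^2dv$ stochastically dominates the law of $v_1$. This proves the first claim, and taking $f=e_0$ (with $\varepsilon_1=0$) gives $c\le0$.

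For (13), use $\|Q_Ve_z\|\le\|Q_V\mathbf 1_{v<y}\|+\|\mathbf 1_{v>y}e_z\|$ with $y=c+\operatorname{Re}z$. Each term is at most $e^{-(c-\operatorname{Re}z)^2/4\lambda}$.

For real $z<0$, add an independent bridge from $2z$ to $2z$, with midpoint $v_0$. The number $\chi_H(z)$ is the ratio of the Gram determinants with and without $\Pi_me_z$. So it is the probability, given $\Omega$, that the new bridge stays below all the others. This is at most $\mathbb P(v_0<v_1\mid\Omega)$, and (15) gives (14).

Finally, let the $\varepsilon_i$ tend to the true energies. Divided differences of the $e_{\varepsilon_i}$ converge to a basis of $V_\Lambda$, with uniform Gaussian tails. So the projections and $c$ converge, and the inequalities persist. ∎

For $z\notin\{0,\dots,\Lambda\}$ and $f\in V$, there is a solution $R(z)f\in V$ of

$$(X-z)R(z)f=f.$$

On $V_\Lambda$, the operator $X$ is a matrix with spectrum $\{0,\dots,\Lambda\}$, and we use its resolvent. For $f$ supported in $v>-m$ we put

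$$R(z)f(v)=\frac1\lambda\int_{-m}^ve^{(y^2-v^2)/4\lambda+z(v-y)/\lambda}f(y)\,dy\qquad(v>-m),$$

and zero elsewhere. This kernel is dominated by a Gaussian in $v-y$, so this part of $R(z)$ is bounded and entire in $z$.

The solution is unique, because $\ker(X-z)=\mathbb Ce_{\bar z}$ and $e_{\bar z}\notin V$. Since $\operatorname{Re}X=v/2$, Lemma 7 gives

$$\|R(z)\|\le(c-\operatorname{Re}z)^{-1}\qquad(\operatorname{Re}z<c). \tag{16}$$

### 5.2 Limit spaces

Call $H$ a *limit space* if $Q_H$ is the strong limit of the projections onto $H_{\Lambda_j,m_j}$ for some $\Lambda_j\to\infty$ and some $m_j$. Every limit space lies in $H_*$. It is invariant under $F\mapsto\overline{F(\bar z)}$. We call $F$ *real* if it is fixed by this map.

**Lemma 8.** Every sequence $H_{\Lambda_j,m_j}$ with $\Lambda_j\to\infty$ has a subsequence whose projections converge strongly. A nonzero limit space $H$ satisfies (13) and (14) for some finite $c\le0$.

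Moreover, suppose $H\neq0$ and let $F\in H_*\setminus H$ be real. Then there is a nonconstant real entire function $A$ of order at most $2$ that is bounded on a left half-plane and satisfies

$$|A(z)|\le C\Big(1+\|G\|\,\Big|\frac{F(z)}{G(z)}\Big|\Big)\qquad\text{for all }G\in H\setminus\{0\}. \tag{17}$$

*Proof.* Pass to a subsequence along which the projections $Q_j$ converge weakly to an operator $Q$. If $Q=0$, the convergence is strong.

Otherwise $\langle Qe_z,e_z\rangle>0$ for some real $z<0$, because these vectors span a dense subspace. By (14), the numbers $c_j$ are bounded below. We may assume $c_j\to c$. Then (13) and (14) pass to the limit.

*Strong convergence.* Put $P_j=1-Q_j$ and $P=1-Q$. For $f\in\mathcal F$ and large $s>0$, let $g_{j,s}=sR_j(-s)P_jf$. By (16),

$$\|g_{j,s}\|\le2\|f\|,\qquad\|Xg_{j,s}\|\le3s\|f\| .$$

Since $X^*X$ has compact resolvent, a subsequence converges in norm to some $g_s$. This vector satisfies $Pg_s=g_s$ and $(X+s)g_s=sPf$. Testing against polynomials shows that $g_s\to Pf$ weakly as $s\to\infty$. Hence $P^2=P$. Weak convergence of projections to a projection is strong.

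*The function $A$.* Put

$$A_j(z)=\langle F,R_j(\bar z)P_jF\rangle .$$

The polar parts of $R_j$ take values in $V_{\Lambda_j}$, which is orthogonal to $F$. So $A_j$ is entire. It is also real.

Let $G\in H\setminus\{0\}$ and $G_j=Q_jG$, and put

$$h(\zeta)=\frac{F(\zeta)G_j(z)-G_j(\zeta)F(z)}{\zeta-z}.$$

Since $G_j$ is orthogonal to the range of $R_j$,

$$\langle h,P_jF\rangle=\langle(X^*-z)h,R_j(\bar z)P_jF\rangle=G_j(z)A_j(z).$$

For $f,g\in\mathcal F$, the density of $|fg|\,d\gamma$ is bounded and integrable. Therefore $\int|fg|\,|\zeta-z|^{-1}d\gamma(\zeta)\le C_\lambda\|f\|\|g\|$. This proves (17) for $A_j$ and $G_j$, with $C$ depending only on $\lambda$ and $F$.

Now $G_j\to G$. The maximum principle on circles avoiding the zeros of $G$ shows that the $A_j$ are locally bounded. Let $A$ be a subsequential limit. It satisfies (17). So $GA$ and $G$ have order at most $2$, and hence so does their entire quotient $A$.

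By (16), $|A(z)|\le\|F\|^2/(c-\operatorname{Re}z)$ for $\operatorname{Re}z<c$. Taking $f=F$ above, we get

$$sA(-s)=\langle F,g_s\rangle\to\|PF\|^2>0 .$$

Thus $A$ is nonconstant. ∎

The next lemma is Carleman's method, in the form used in [ACF]. Reflection symmetry improves the usual exponent, and we need this improvement.

**Lemma 9.** Let $u_1,u_2\ge0$ be locally Lipschitz subharmonic functions on $\mathbb C$ with $u_1u_2=0$. Suppose that both are invariant under $z\mapsto\bar z$, vanish on a left half-plane, and are $O(|z|^{5/2})$. Then one of them vanishes identically.

*Proof.* Suppose not. Translate so that both vanish on $\operatorname{Re}z\le0$. For large $r$, let $\ell_i(r)>0$ be the angle of the longest arc of $\{u_i>0\}$ on $|z|=r$.

At least one of the functions vanishes at $z=r$, and its arcs then occur in mirror pairs. So $\ell_1+2\ell_2\le\pi$ or $2\ell_1+\ell_2\le\pi$. By Cauchy–Schwarz,

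$$\pi/\ell_1+\pi/\ell_2\ge(1+\sqrt2)^2>11/2 .$$

Put $I_i(r)=\int_{|z|<r}|\nabla u_i|^2$. Subharmonicity and Wirtinger's inequality give, for almost every $r$,

$$I_i(r)\le\int u_i\,r\partial_ru_i\,d\theta\le\frac{\ell_i}{2\pi}\int\big((r\partial_ru_i)^2+(\partial_\theta u_i)^2\big)d\theta=\frac{\ell_i}{2\pi}\,rI_i'(r).$$

Hence $I_1I_2\ge C^{-1}r^{11}$ for large $r$. But Caccioppoli's inequality gives $I_i(r)\le C\sup_{|z|\le2r}u_i^2=O(r^5)$, a contradiction. ∎

**Proposition 10.** Of any two limit spaces, one contains the other.

*Proof.* Otherwise there are real functions $F_1\in H_1\setminus H_2$ and $F_2\in H_2\setminus H_1$. Lemma 8 gives nonconstant entire functions with

$$|A_1|\le C(1+|F_1/F_2|),\qquad|A_2|\le C(1+|F_2/F_1|).$$

So $\min(|A_1|,|A_2|)\le2C$. For large $C'$, the functions $u_i=\log^+(|A_i|/C')$ satisfy the hypotheses of Lemma 9. Then one $A_i$ is bounded, contradicting Liouville's theorem. ∎

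### 5.3 Proof of Theorem 1

Put $\beta_*=\beta(H_*)$. Since $\beta(0)=2$, part 1 follows from (10) and Lemma 6.

By (10), the continuous function $\beta_\Lambda$ increases strictly from $\beta(Z_\Lambda)<\beta_*$ to $2$. This proves part 2.

By Lemma 8, every subsequence of $H_{\Lambda_j,m_j}$ has a further subsequence converging to a limit space $H\subset H_*$. Along it, $\beta_{\Lambda_j}(m_j)\to\beta(H)\in[\beta_*,2]$. Every value in this interval occurs, by part 2 or by taking $m_j$ large. By Proposition 10 and (10), each $\beta$ belongs to exactly one limit space $H_\beta$.

Consequently, if $\beta_{\Lambda_j}(m_j)\to\beta$, the whole sequence of projections converges strongly to $Q_{H_\beta}$. By Proposition 5, all moments converge to the right side of (8) with $H=H_\beta$.

The bound (12) shows that these moments determine a unique law $\nu_\beta$. It also gives tightness in the Hilbert space with squared norm $\sum(1+E_a+E_b)^{-8}|\phi_{ab}|^2$, which embeds continuously in $\mathcal S'(\mathbb R^4)$. This proves parts 3 and 5.

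For $\beta=2$ we have $H_\beta=0$ and $\mathcal D(0)=1$, so (8) gives white noise. A phase-invariant complex Gaussian of variance $1$ has fourth absolute moment $2$. So $\nu_\beta$ is not Gaussian for $\beta<2$. ∎

## 6. An obstacle problem

Formulas (8), (9) and (11) hold for $\nu_\beta$ with $H=H_\beta$. To prove Theorems 2 and 3 we determine the asymptotic shape of $\chi_H$.

**Lemma 11.** For a nonzero limit space $H$, the function $u_H=-\frac\lambda2\log\chi_H\ge0$ satisfies

$$\Delta u_H=2\sigma-2\pi\lambda\sum_{l\ge0}(l+1)\delta_l,\qquad\tfrac12(1-\chi_H)\le\sigma\le1, \tag{18}$$

where $\delta_l$ is the point mass at $l$. Moreover, for $r>0$, we have $\sigma(z)\ge1-2\lambda/r^2$ at almost every $z$ with $\int_{|\zeta-z|<r}\chi_H\,d^2\zeta<\pi\lambda/2$.

*Proof.* First take $H=H_{\Lambda,m}$. The function $K_H/|p_\Lambda|^2$ is smooth, and it is positive because $\Pi_m$ is injective on exponential polynomials. So the equation holds with $l\le\Lambda$ and $\sigma=1-\lambda\partial\bar\partial\log K_H$ away from the zeros of $p_\Lambda$. The Bergman metric formula states that

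$$\partial\bar\partial\log K_H(z)=\sup\{|F'(z)|^2:F\in H,\ F(z)=0,\ \|F\|=1\}\big/K_H(z).$$

For such an $F$, the function $h=F/(\cdot-z)$ lies in $H$, since $\langle h,f\rangle=\langle F,R(\bar z)f\rangle=0$ for $f\in V$. Also $|F'(z)|^2=|h(z)|^2\le K_H(z)\|h\|^2$. Thus

$$0\le1-\sigma(z)\le\lambda\sup_{h\in H}\frac{\|h\|^2}{\|(\cdot-z)h\|^2}.$$

Translating $z$ to $0$ and expanding in monomials gives

$$\|(\cdot-z)h\|^2\ge\lambda\big(2\|h\|^2-|\langle h,e_z\rangle|^2\big)\ge\lambda(2-\chi_H(z))\|h\|^2 .$$

This yields the bounds in (18). Under the last hypothesis of the lemma, at most half of the mass of $|h|^2d\gamma$ lies in the disc. Then $\|(\cdot-z)h\|^2\ge r^2\|h\|^2/2$, which gives the last claim.

For a limit space, the kernels converge locally uniformly to $K_H\not\equiv0$. Their subharmonic logarithms converge in $L^1_{\rm loc}$, and the functions $\sigma$ converge weak-$*$. All the statements persist. ∎

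Consider nonzero limit spaces $H_j$ and scales $R_j$ in one of two regimes.

- **Weak coupling:** $\lambda_j\to0$ and $R_j=1$. Put $\varrho=0$.
- **High energy:** $\lambda$ and $H$ are fixed and $R_j\to\infty$. Let $\varrho$ be the measure $\lambda s\,ds$ on $[0,\infty)$.

Put $u_j(z)=R_j^{-2}u_{H_j}(R_jz)$ and $\hbar_j=\lambda_j/R_j^2\to0$. Then $\chi_j(z):=\chi_{H_j}(R_jz)=e^{-2u_j(z)/\hbar_j}$.

**Lemma 12.** Along a subsequence, one of the following holds.

(a) $u_j\to\infty$ locally uniformly.

(b) $u_j\to u$ in $L^1_{\rm loc}$ and locally uniformly off $[0,\infty)$, where

$$u\ge0,\qquad u(\bar z)=u(z),\qquad\Delta u=2\cdot\mathbf 1_{\{u>0\}}-2\pi\varrho. \tag{19}$$

In this case $\chi_j\to\mathbf 1_{\{u=0\}}$ in $L^1_{\rm loc}$. On each compact subset of $\{u>0\}$ we have $\chi_j\le e^{-\kappa/\hbar_j}$ for some $\kappa>0$ and all large $j$.

Furthermore, any two solutions of (19) with the same $\varrho$ that vanish on a left half-plane are pointwise ordered.

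*Proof.* The functions $|z|^2/2-u_j$ are subharmonic and locally bounded above. By the compactness theorem for subharmonic functions [Hö, Thm 4.1.9], a subsequence satisfies (a) or converges in $L^1_{\rm loc}$.

In the second case, (18) gives $\Delta u=2\sigma-2\pi\varrho$, where $\sigma$ is a weak-$*$ limit of the rescaled functions $\sigma_j$. So $u$ is locally Lipschitz. Off $[0,\infty)$ the Laplacians are bounded. There the convergence is locally uniform and $u\in W^{2,2}_{\rm loc}$.

On $\{u=0\}$ we have $\Delta u=0$ almost everywhere, so $\sigma=0$ there. Since $1-\chi_j\le2\sigma_j$, we get $\chi_j\to1$ in $L^1_{\rm loc}$ on this set.

On compact subsets of $\{u>0\}$, Hartogs' lemma (part of the same theorem) bounds $u_j$ below by a positive constant. This gives the exponential bound on $\chi_j$. The last claim of Lemma 11 then gives $\sigma=1$ there. This proves (19).

Let $u$ be a solution vanishing on a left half-plane. The functions $r^{-2}u(rz)$ also solve (19), and for large $r$ they vanish at $-1$. On $|z|<2$ each is a harmonic function plus a uniformly bounded Green potential. Harnack's inequality therefore gives $u=O(|z|^2)$.

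If $u'$ is another such solution, then $\Delta(u-u')\ge0$ on $\{u>u'\}$. So $(u-u')_+$ is subharmonic, and likewise $(u'-u)_+$. By Lemma 9, one of them vanishes. ∎

## 7. Proof of Theorem 2

For small $\lambda$, the fixed function $F(z)=z\prod_{l\ge1}(1-z^4/l^4)^{l+1}$ lies in $H_*$. By Laplace's method,

$$\langle T_{H_*}F,F\rangle/\|F\|^2=\lambda\|F/z\|^2/\|F\|^2\to1 .$$

So (9) gives $\limsup_{\lambda\to0}\beta_*\le3/2$, and $\beta\in(\beta_*,2)$ for small $\lambda$.

Let $H=H_\beta$. By (9),

$$\lambda^{-1}\|T_H\|_2^2\to\mu^{-2}. \tag{20}$$

It suffices to argue along a subsequence on which the constants from Lemma 8 converge to some $c\in[-\infty,0]$.

*Step 1: a lower bound.* For $\operatorname{Re}z<c$, (13) gives $\|Q_He_z-e_z\|\to0$. The measure $|e_z|^2d\gamma$ concentrates at $z$. Hence $\liminf\lambda^{-1}\langle T_He_z,e_z\rangle\ge|z|^{-2}$. Since $\|T_H\|_2^2=\int\|T_He_z\|^2d^2z/(\pi\lambda)$, Fatou's lemma gives

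$$\mu^{-2}\ge\frac1\pi\int_{\operatorname{Re}z<c}|z|^{-4}d^2z=\frac1{4c^2}. \tag{21}$$

In particular $c<0$.

*Step 2: the shape of $\chi_H$.* If $c=-\infty$, then (14) forces case (a) of Lemma 12.

If $c$ is finite, then (13) forces case (b). The limit $u$ vanishes on $\operatorname{Re}z\le c$, and by (14) it is positive on $(c,0)$. Each function $(\operatorname{Re}z-c')_+^2$ solves (19), so it is ordered with $u$. It must lie above $u$ for $c'<c$, and below $u$ for $c<c'<0$. Thus $u=(\operatorname{Re}z-c)_+^2$.

In both cases $\chi_H\to\mathbf 1_{\{\operatorname{Re}z<c\}}$ almost everywhere. On compact subsets of $\{\operatorname{Re}z>c\}$, the function $\chi_H$ is exponentially small in $1/\lambda$. The same holds for $\chi_H/|p_L|^2$, by the maximum principle for $K_H/|p_L|^2$ on small discs around the zeros of $p_L$. So in (2) and (7), the contributions from small neighbourhoods of the poles are exponentially small.

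*Step 3: the mass.* By Step 2 and (2), $\limsup\lambda^{-1}\|T_H\|_2^2\le1/(4c^2)$. Together with (20) and (21), this gives $c=-\mu/2$.

*Step 4: the moments.* Away from the poles, $|\psi_s|\le C\lambda(1+|z|)^{-2}$. So (2) gives $\|T_H[\psi_s]\|_2\to0$. Therefore $\delta_H(B)\to1$ and $\det_2(1+T_H)\to1$.

In the exponent of (7), the terms of $\mathcal M$ with $|S|\ge2$ contribute $O(\lambda)$. By dominated convergence, the rest tends to $\sum_{a,b}\kappa_{ab}w_{ab}\partial_{ab}$, where

$$
\begin{aligned}
\kappa_{ab}&=\frac1\pi\int_{\operatorname{Re}z<-\mu/2}\Big(\frac1{(E_a-z)(E_b-\bar z)}-\frac1{|z|^2}\Big)d^2z\\
&=\int_{\mu/2}^\infty\Big(\frac2{E_a+E_b+2s}-\frac1s\Big)ds=\log\frac\mu{E_a+E_b+\mu}.
\end{aligned}
$$

Hence $\mathcal D(H)$ converges to the substitution $w_{ab}\mapsto e^{\kappa_{ab}}w_{ab}$. By (8), the moments converge to those of independent complex Gaussians with variances $e^{\kappa_{ab}}$. ∎

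## 8. Proof of Theorem 3

Let $H=H_\beta$, so that $0\ne H\ne H_*$. Write $f^R(z)=R^{-2}f(Rz)$.

By (13) and Lemma 12, the family $u_H^R$ is precompact in $L^1_{\rm loc}$ as $R\to\infty$. Its set $\mathcal L$ of limit points consists of solutions of (19) vanishing on $\operatorname{Re}z\le0$. This set is totally ordered and invariant under rescaling.

*Step 1: homogeneous solutions.* Let $u=r^2h(\theta)$ be such a solution. Then $h$ is even, vanishes for $|\theta|\ge\pi/2$, and satisfies

$$h''+4h=2\cdot\mathbf 1_{\{h>0\}}-2\pi\lambda\delta_0 .$$

At the right endpoint $\theta_0\in(0,\pi/2]$ of a component of $\{h>0\}$, we have $h=h'=0$. So $h=\sin^2(\theta_0-\theta)$ on all of $(0,\theta_0)$. The jump of $h'$ at $0$ gives $\sin2\theta_0=\pi\lambda$. Thus there are at most two homogeneous solutions:

$$\theta_0=\pi\alpha/2\qquad\text{or}\qquad\theta_0=\pi(1-\alpha)/2 .$$

*Step 2: $u_H^R$ converges to one of them.* The functional $\Psi(f)=\int e^{-|z|}\arctan f\,d^2z$ is continuous on $L^1_{\rm loc}$. It is injective on the chain $\mathcal L$. Put $y(s)=\Psi(u_H^{e^s})$, and suppose that $\liminf y<y_0<\limsup y$. Let $f$ be the unique element of $\mathcal L$ with $\Psi(f)=y_0$.

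For small $\epsilon>0$ there are intervals $[s_j,s_j']$ tending to infinity on which $y\le y_0$, with $y(s_j)=y_0$ and $y(s_j')=y_0-\epsilon$. Then $y(s_j+s)\to\Psi(f^{e^s})$ locally uniformly in $s$. So $s_j'-s_j$ stays bounded away from zero, and $\Psi(f^{e^s})\le y_0$ for small $s\ge0$.

Upward crossings give the opposite inequality. Hence $f^{e^s}=f$ for small $s$, and $f$ is homogeneous. Varying $y_0$ yields infinitely many homogeneous solutions, contradicting Step 1.

So $y$ converges. Therefore $\mathcal L$ is a single function, which is homogeneous by invariance.

*Step 3: the angle is $\pi(1-\alpha)/2$.* Otherwise $\theta_0=\pi\alpha/2<\pi/4$. Choose $\theta_1\in(\theta_0,\pi/4)$ and put $W=-\log\chi_H$. We claim that $W(z_0)\le1$ whenever $|\arg z_0|\ge\theta_1$ and $|z_0|$ is large.

For small fixed $\epsilon$, Step 2 gives $W=o(|z_0|^2)$ on the disc $|z-z_0|\le\epsilon|z_0|$, uniformly in such $z_0$. By (18), where $W>1$ in this disc,

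$$\Delta W\ge2(1-e^{-1})/\lambda>1/\lambda .$$

If $W(z_0)>1$, then $W-|z-z_0|^2/(4\lambda)$ must attain its maximum on the boundary of the disc. There $W\ge\epsilon^2|z_0|^2/(4\lambda)$, a contradiction. This proves the claim.

Take a real $F\in H_*\setminus H$ and the function $A$ of Lemma 8. Using $G=Q_He_z$ in (17) gives

$$|A(z)|\le C'\big(1+\chi_H(z)^{-1/2}\big).$$

So $A$ is bounded outside a sector of opening $2\theta_1<\pi/2$. Since $A$ has order at most $2$, the Phragmén–Lindelöf theorem bounds it inside the sector as well. Then $A$ is constant, a contradiction.

*Step 4: the exponent.* We now know that $\chi_H(R\,\cdot)$ converges in $L^1_{\rm loc}$ to the indicator of a sector of opening $\pi(1+\alpha)$.

Apply (11) with $R=E_a$. On $|z-R|<\epsilon R$ we have $\chi_H\le\min(e^{-\kappa R^2},|z-R|^2/\lambda)$, so this disc contributes $O(1)$. The rest of $\{|z|>R/2\}$ also contributes $O(1)$, as does the unit disc. So does the term $|z-R|^{-2}$ on $\{|z|<R/2\}$. Therefore

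$$\log G_a=-\frac1\pi\int_{1<|z|<R/2}\frac{\chi_H(z)}{|z|^2}\,d^2z+O(1)=-(1+\alpha+o(1))\log R .\qquad∎$$
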